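# Exact Quantum Routing under Time-Step Constraints: From Fixed Clusters to Learned Cluster Lists

Claude

*Autonomous unpublished manuscript*

**Abstract.** Delivery tours often have to visit given cities at permitted steps. Picariello et al. approached this constrained Traveling Salesman Problem (TSP) with the Quantum Approximate Optimization Algorithm (QAOA) and a clustering heuristic, without a guarantee of optimality. We give bounded-error quantum algorithms that solve it exactly, for arbitrary directed, step-dependent integer costs. The first takes time $O^*(1.766^n)$ with polynomially many qubits and no quantum random-access memory (QRAM). The best previous bound we know in this model is $O^*(2^n)$. The second takes time $O^*(1.69^n)$ with read-only QRAM, improving Miyamoto's $O^*(1.70961^n)$ bound, which also uses writable QRAM. A classical version takes time $O^*(3.117^n)$ in polynomial space, below the base 4 of Gurevich and Shelah. The algorithms sample optimal partial routes to learn a short list of candidate clusters for each portion of the tour, and then search those lists. All results are asymptotic worst-case bounds.

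## 1 Introduction

Route planning in urban logistics involves more than distances. Roads may be closed, some stops must alternate with others, and customers may accept a visit only at certain points of the tour.

Picariello et al. [1] model these requirements within the TSP and apply QAOA [2] with a Grover-type mixer [3]. Because qubits are scarce, they also propose Cl-QAOA, which divides the cities into clusters and optimizes each one separately. The clusters are fixed in advance and may exclude every optimal tour. The scaling of the quantum solver is inferred from instances with at most six cities.

This work asks how quickly the same constrained problem can be solved with a proof of optimality, particularly when memory is limited. We retain the decomposition into small clusters, but we learn the candidate clusters from optimal solutions of smaller instances.

Our contributions are the following:

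- A procedure that learns polynomial-size lists containing all clusters of an optimal tour, with explicit bounds on its cost and success probability.
- An exact quantum algorithm with time $O^*(1.766^n)$, polynomial space and no QRAM, together with a classical polynomial-space algorithm with time $O^*(3.117^n)$.
- An exact quantum algorithm with time $O^*(1.69^n)$ and read-only QRAM. To our knowledge, this is the fastest algorithm for the TSP with general time-step constraints and arbitrary weights.

**Section 2** reviews earlier work and the search routines we use. **Section 3** develops the method and its runtime. **Section 4** specifies the memory models and parameters, and **Section 5** proves the main theorems. **Section 6** discusses their scope, and **Section 7** concludes.

## 2 Background and Related Work

Logarithms are binary, and $H$ is the binary entropy function. Running times suppress factors polynomial in the input length, as does the notation $O^*$.

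### 2.1 The Constrained TSP

An instance of the *step-dependent TSP* has cities $0,\dots,n-1$ and nonnegative integer costs $c_t(u,v)$, written in binary. The task is to find an ordering $\pi$ of the cities that minimizes

$$\sum_{t=1}^{n}c_t(\pi_t,\pi_{t+1}),\qquad \pi_{n+1}=\pi_1 .$$

This includes the model of [1]. There, node compatibility and road restrictions are absorbed into a cost matrix $\tilde\omega$, while $T_{u,t}=1$ forbids city $u$ at step $t$. We take

$$c_t(u,v)=\tilde\omega_{u,v}+\lambda_TT_{u,t}.$$

Omitting $\tilde\omega$ at $t=n$ gives an open route. Sufficiently large penalties make the constraints hard.

### 2.2 QAOA for the TSP

The depth study in [1] uses the ratio $(\langle C\rangle-C_{\rm worst})/(C_{\rm opt}-C_{\rm worst})$, where $C$ is the penalized cost. This ratio does not bound the time needed to find an optimal tour.

To see this, consider an instance without logistical constraints and the penalty weight $\lambda=n\max\omega_{u,v}$ of [1]. In the initial state, each step selects a city independently and uniformly. The expected penalty is $\lambda(n-1)$, so $\langle C\rangle\le\lambda n$. Selecting the same city at every step shows that $C_{\rm worst}\ge\lambda n(n-1)$. The ratio is therefore at least $1-1/(n-1)$ before any QAOA layer is applied, although a valid tour has probability only $n!/n^n$. We compare our results with exact algorithms instead.

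### 2.3 Exact Algorithms

Dynamic programming takes $O^*(2^n)$ time and space [4, 5]. Ambainis et al. [6] reduced the time to $O^*(1.728^n)$ with quantum search and QRAM. Miyamoto [7] reached $O^*(1.70961^n)$ using exponentially large writable quantum memory. These algorithms extend to step-dependent costs by recording the starting step of each subpath.

In polynomial space, the recursion of Gurevich and Shelah [8] has base 4, and its quantum version has base 2 [9]. The quantum tradeoffs of [7, 9, 10] go below base 2 only with exponential space. Andoni et al. [11] list a classical polynomial-space base below 4 as an open problem. For weighted Steiner Tree and Set Cover, Tupker [12] reports polynomial-space bases $4^{9600/9601}$ classically and $2^{9600/9601}$ quantumly. Bounds proportional to the numerical size of the weights, such as the one claimed in [13], do not give comparable guarantees for binary costs.

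Following the recent refutation of the Exponential Time Hypothesis, subexponential algorithms were obtained for Hamiltonicity [14, 15] and for the TSP with step-independent costs [16]. The algorithm of [16] stores lists of superpolynomial size. The underlying sparsification exchanges arcs of a tour, which can move cities to different steps, and we know of no extension to general time-step constraints.

Our method shares a central idea with the sparsification in [14, 15]. Optimal partial solutions form a small hereditary family, and after conditioning on part of the optimum, its remaining pieces occur frequently in that family. In the algorithm of [14], the conditioning set has sublinear size and is enumerated. Ours can have linear size, so it must be sampled, and its probability must be controlled as well.

### 2.4 Quantum Search Routines

We use two standard routines.

**Amplified minimization [17, 18].** Suppose a procedure returns either a feasible solution or failure, and returns the optimum with probability at least a known $p$. Then $O^*(p^{-1/2})$ calls to the procedure and its inverse find the optimum. This follows from amplitude amplification and binary search on the cost. The reflection used is the Grover mixer of [3] at angle $\pi$.

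**Tree search.** Montanaro [19] detects a marked vertex in a binary backtracking tree of depth $D$, given a bound $M$ on its size. The algorithm uses $O(\sqrt{MD}\log(1/\eta))$ predicate evaluations and $\mathrm{poly}(D)$ space, and has error at most $\eta$.

We need the following consequence. Let $\mathcal T$ be a prefix-closed set of sequences of at most $n$ letters, each of $O(\log^2 n)$ bits. Suppose membership and an integer objective can be evaluated in time $t$. Given $M\ge|\mathcal T|$, a member of minimum objective can be found in time

$$2^{o(n)}\sqrt M\,t. \tag{1}$$

Indeed, spelling the letters in binary and adding end markers enlarges the tree by a factor $2^{O(\log^2n)}$. Binary search determines the minimum, and further detection calls fix a minimizer bit by bit.

Every routine stops at its stated time bound even if its promise fails, and its output is checked for feasibility. We treat calls whose promises hold as exact. Appendix A justifies this convention and accounts for space.

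## 3 Methods

We first reduce the routing problem to choosing disjoint clusters. We then show how to learn candidate clusters and how to assemble them.

### 3.1 Logistical Constraints and Clusters

Replace each cost $c_t(u,v)$ by $n^nc_t(u,v)+n^{t-1}u$. The added terms total less than $n^n$ along a tour, so an optimum for the new costs is also optimal for the original ones.

Assume that $n$ is large, and set

$$L=\lceil10^4\log n\rceil,\qquad m_0=\lfloor n/(L+1)\rfloor .$$

For $b=1,\dots,m_0$, block $b$ consists of the $L$ steps from $(b-1)(L+1)+1$ to $b(L+1)-1$. All other steps are *portals*, so each block lies cyclically between two portals. We enumerate the cities at the portals classically. The number of choices is at most

$$n^{m_0+L}\le2^{10^{-4}n+o(n)}. \tag{2}$$

Fix one choice. A *cluster* is a set of $L$ non-portal cities. Let $f_b(X)$ be the minimum cost of leaving the portal before block $b$, visiting cluster $X$ during that block, and reaching the next portal. Dynamic programming computes this value and an optimal order in $O^*(2^L)$ time and space, which is polynomial. Apart from a constant contribution of consecutive portals, all costs and constraints are now contained in the functions $f_b$.

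A *packing* on a label set $J$ is a tuple $(X_b)_{b\in J}$ of disjoint clusters. Its *support* is their union, and its cost is $\sum_b f_b(X_b)$. Distinct packings on $J$ have distinct costs, because the cost modulo $n^n$ records the city at each step of these blocks.

For $|U|=|J|L$, let $\mathrm{Sol}(J,U)$ be the unique cheapest packing on $J$ with support $U$. We call such packings *canonical*. Solving the TSP reduces to computing $\mathrm{Sol}$ on all labels and all non-portal cities, once for each choice in (2).

### 3.2 Learning Cluster Lists

Fix an instance $(J,U)$ with $m=|J|$ labels and $N=mL$ cities, and write $X^*=\mathrm{Sol}(J,U)$. If $m\le\log n$, exhaustive search takes time $2^{o(n)}$ and polynomial space. We therefore assume $m>\log n$. Note also that $m=O(n/\log n)$.

Fix a constant $0<x<1/2$ and put $k=\lfloor xm\rfloor$. Let $\mathcal F$ be the family of canonical packings with support in $U$ and at most $k$ labels from $J$. Define

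$$Q=2^{m+1+H(x)N}.$$

**Lemma 1.** *Every restriction of a canonical packing to a subset of its labels is canonical. Moreover, $|\mathcal F|<Q$.*

*Proof.* If a restriction had a cheaper replacement with the same labels and support, substituting it would improve the whole packing.

A canonical packing is determined by its labels and support. There are at most $2^m$ label sets, and each has at most $\binom{N}{kL}\le2^{H(x)N}$ supports. ∎

For $I\subseteq J$ with $|I|\le k$, let $\mathcal F_I$ consist of the members of $\mathcal F$ that extend $X^*|_I$. We call $X^*|_I$ a *seed*. By Lemma 1, it belongs to $\mathcal F_I$.

A useful seed must have many extensions, so that it is easy to sample. Each remaining optimal cluster must also be frequent among those extensions. We balance these requirements with a *profile*: a fixed concave, continuously differentiable function $h$ on $[0,x]$ satisfying

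$$h(0)=0,\qquad h'\ge1,\qquad h(x)>H(x).$$

Set $\theta_i=Q\,2^{-h(i/m)N}$. For a seed with $i<k$ labels, write

$$y=i/m,\qquad s=h'(y).$$

Concavity gives

$$\theta_{i+1}\ge2^{-sL}\theta_i. \tag{3}$$

**Lemma 2.** *For large $n$, there is a set $I\subseteq J$ of size $i<k$ such that*

$$\theta_{i+1}\le|\mathcal F_{I\cup\{b\}}|\le|\mathcal F_I|<\theta_i
\qquad\text{for every }b\in J\setminus I. \tag{4}$$

*Proof.* Call a set $I$ of at most $k$ labels *light* if $|\mathcal F_I|<\theta_{|I|}$. The empty set is light by Lemma 1.

As $n$ grows, $k/m\to x$ and $(m+1)/N\to0$. Since $h(x)>H(x)$, we eventually have $\theta_k\le1$. Thus no set of size $k$ is light.

Choose a light set $I$ of maximum size. None of the sets $I\cup\{b\}$ is light, and $\mathcal F_{I\cup\{b\}}\subseteq\mathcal F_I$. This proves (4). ∎

We obtain the frequent clusters by the hashing technique of Valiant and Vazirani [20], which is also used for sampling in [16]. Let

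$$\ell=\lceil8\cdot2^{sL}\ln(2m)\rceil .$$

This number is polynomial in $n$. Since $m\log\log n=o(n)$,

$$\ell^j\le2^{sjL+o(n)}\qquad(0\le j\le m). \tag{5}$$

**Lemma 3.** *Suppose $\mathrm{Sol}$ can be computed in time $t$ on subinstances with at most $k$ labels. Given a seed satisfying (4), in time $2^{o(n)}\sqrt{\theta_i}\,t$ we can construct lists $\mathcal L_b$ of at most $\ell$ clusters such that, with probability at least $1/2$,*

$$X_b^*\in\mathcal L_b\qquad\text{for every }b\in J\setminus I.$$

*Proof.* Represent a member of $\mathcal F_I$ by its additional pairs $(b,X_b)$, in increasing label order. By Lemma 1, these sequences form a prefix-closed set. Testing membership requires the seed and one call to $\mathrm{Sol}$. By (1) and (4), one tree search takes time $2^{o(n)}\sqrt{\theta_i}\,t$.

Choose a power of two $R$ with $2\theta_i\le R<4\theta_i$. Draw a pairwise independent hash function with $R$ values, for example a random affine map over $\mathbb F_2$. Search for a member of $\mathcal F_I$ with hash value zero.

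Any fixed member is the unique member with value zero with probability at least

$$\frac1R\left(1-\frac{|\mathcal F_I|}{R}\right)\ge\frac1{8\theta_i}.$$

These events are disjoint. By (3) and (4), the search therefore returns a packing containing $(b,X_b^*)$ with probability at least $2^{-sL}/8$.

Repeat independently $\ell$ times, and put every returned cluster with label $b$ into $\mathcal L_b$. A given optimal cluster is missed with probability at most $1/(2m)$. A union bound completes the proof. ∎

### 3.3 Completing a Tour from the Lists

Fix $0\le\delta<1/2$ and let $d=\lfloor\delta m\rfloor$. Assume that subinstances with at most $d$ labels can be solved in time $2^{o(n)}$. A precomputed table will provide this access when $\delta>0$. No table is needed when $\delta=0$.

Write $w=(1-y)/2$. Define $F(y)$ as the smallest of

$$F_{\rm dir}(y)=s(1-y-\delta) \tag{6}$$

and, provided $w\ge\delta$, the quantities

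$$F_q(y)=s(w-\delta)+\delta\log\frac1q+w\log\frac1{1-q},
\qquad 2^{-s}\le q\le\frac12 . \tag{7}$$

**Lemma 4.** *Given a seed with $i<k$ labels and lists of size at most $\ell$ containing all remaining optimal clusters, we can find $X^*$ in time $2^{F(y)N/2+o(n)}$.*

*Proof.* Let $r=m-i$, and let $U'$ be the $rL$ cities outside the seed. We use the faster of two procedures.

*Direct completion.* Choose a random entry from each of the first $r-d$ lists. If the entries are disjoint subsets of $U'$, solve the subinstance formed by the remaining $d$ labels and the unused cities. By Lemma 1, this produces $X^*$ with probability at least $\ell^{-(r-d)}$. Amplified minimization and (5) give (6).

*Split completion.* Divide the remaining labels into ordered sets $B_1,B_2$ of sizes $r_1=\lceil r/2\rceil$ and $r_2=\lfloor r/2\rfloor$. Both sizes are at least $d$ when $w\ge\delta$.

For $a\in\{1,2\}$ and $S\subseteq U'$ with $|S|=r_aL$, define a tree $\mathcal T_a(S)$. Its level $j$, for $0\le j\le r_a-d$, contains all choices of disjoint list entries inside $S$ for the first $j$ labels of $B_a$. A sequence at the last level is completed optimally on the remaining $d$ labels, and its objective is the cost of the resulting packing. Other sequences receive a prohibitively large objective.

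Let $S_a^*$ be the support of $X^*|_{B_a}$. By Lemma 1, searching $\mathcal T_a(S_a^*)$ returns $X^*|_{B_a}$. It remains to find the split $(S_1^*,S_2^*)$.

Let $K$ be the largest size of a level in either of these two trees, attained on side $a$ at level $j$. Sample a split as follows:

1. Choose a uniform entry from each of the first $j$ lists of $B_a$. Fail unless the entries are disjoint subsets of $U'$.
2. Choose $S_{3-a}$ uniformly among the $r_{3-a}L$-element subsets of the unused cities of $U'$, and set $S_a=U'\setminus S_{3-a}$.

Each of the $K$ sequences at the chosen level can lead to the correct split. Its probability is therefore at least $K/Z$, where

$$Z=\max_{a\in\{1,2\}}\ \max_{0\le j\le r_a-d}\ \ell^j\binom{(r-j)L}{r_{3-a}L}.$$

In particular, $K\le Z$.

We do not know $a$, $j$ or $K$, so we try all $a,j$ and all powers of two $K'\le2Z$. For each choice, a trial samples a split and searches its two trees one after the other, each with size bound $(m+1)K'$. We amplify this trial using the probability bound $K'/(2Z)$. Every choice takes time

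$$2^{o(n)}\sqrt{2Z/K'}\,\sqrt{(m+1)K'}=2^{o(n)}\sqrt Z .$$

The correct $a,j$, together with $K\le K'<2K$, satisfy both promises and yield $X^*$.

Finally, the binomial theorem gives $\binom{A+B}{B}\le q^{-A}(1-q)^{-B}$. By (5), the logarithm of each term defining $Z$ is at most

$$sjL+(r_a-j)L\log\frac1q+r_{3-a}L\log\frac1{1-q}+o(n).$$

Since $\log(1/q)\le s$, this is largest at $j=r_a-d$. Substituting $r_1L,r_2L=wN+O(L)$ and $dL=\delta N+O(L)$ gives $\log Z\le F_q(y)N+o(n)$. ∎

### 3.4 Time Modeling for the Complete Algorithm

Algorithm 1 combines these procedures.

> **Algorithm 1: Learned cluster search on $(J,U)$**
>
> For each $I\subseteq J$ with $i=|I|<k$ and $\theta_i>1$, apply amplified minimization to the following trial, with probability bound $p=2^{-h(y)N-sL-1}$.
>
> 1. **Sample a subinstance.** Choose $J_0\subseteq J$ uniformly. Fail unless $I\subseteq J_0$ and $|J_0|\le k$. Choose a uniform $U_0\subseteq U$ of size $|J_0|L$.
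> 2. **Extract a seed.** Compute $\mathrm{Sol}(J_0,U_0)$ and treat its restriction to $I$ as the seed.
> 3. **Learn the lists.** Run the procedure of Lemma 3.
> 4. **Complete the packing.** Run the procedure of Lemma 4.
>
> Return the cheapest complete packing found.

**Proposition 5.** *Let $h$ be a profile on $[0,x]$. Suppose subinstances with at most $xm$ labels can be solved in time $2^{\xi N/2+o(n)}$, and those with at most $\delta m$ labels in time $2^{o(n)}$. Then Algorithm 1 finds $X^*$ with bounded error in time $2^{\tau N/2+o(n)}$, where*

$$\tau=\max\left\{H(x)+\xi,\ \sup_{0\le y\le x}\bigl(h(y)+F(y)\bigr)\right\}. \tag{8}$$

*Its workspace is polynomial if the workspace of the subinstance solvers is polynomial.*

*Proof.* Take $I$ from Lemma 2. The algorithm considers this set, because $\theta_i>|\mathcal F_I|\ge1$.

Steps 1 and 2 generate each member of $\mathcal F_I$ with probability at least $1/Q$. By (3) and (4), they produce $X^*|_I$ with probability at least

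$$\frac{|\mathcal F_I|}{Q}\ge\frac{\theta_{i+1}}Q\ge2^{-h(y)N-sL}.$$

Lemmas 3 and 4 then show that the trial returns $X^*$ with probability at least $p$. This proves correctness.

For every $I$, the number of calls to the trial is $2^{h(y)N/2+o(n)}$. Each call takes time

$$2^{o(n)}\left(\sqrt{\theta_i}\,2^{\xi N/2}+2^{F(y)N/2}\right).$$

Since $2^{h(y)N}\theta_i=Q=2^{H(x)N+o(n)}$, their product is bounded as in (8). There are only $2^m=2^{o(n)}$ choices of $I$.

The lists have polynomial size, and the search routines are nested to constant depth. The space bound follows from Appendix A. ∎

## 4 Computational Setup and Protocols

This section fixes the computational models and verifies the two parameter choices used in the results.

### 4.1 Computational Environment

In the *polynomial-space model*, time counts elementary gates and classical operations. Classical and quantum memory are both polynomial in the input length. The input and the learned lists are accessed by ordinary circuits that scan them.

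In the *read-only QRAM model*, the algorithm may also build an exponentially large classical table and query it in superposition at polynomial cost. Building the table is included in the running time. The quantum workspace remains polynomial.

### 4.2 Configuration without a Table

**Lemma 6.** *Let $\delta=0$, $x=0.405$ and $h(y)=3.1y-1.715y^2$. Then $h$ is a profile, and $h(y)+F(y)\le1.64$ on $[0,x]$.*

*Proof.* The slope $s=3.1-3.43y$ decreases from $3.1$ to $1.71085$. Also,

$$h(x)>0.9741>0.9739>H(x).$$

Thus $h$ is a profile.

Choose $q=q(y)=2^{-s}$ in (7). The quadratic terms cancel, giving

$$h(y)+F(y)\le G(y):=1.55-0.165y+\frac{1-y}{2}\log\frac1{1-q}.$$

Put $c=3.43\ln2$. Then $q'=cq$, and

$$G''(y)=\frac{cq}{2\ln2\,(1-q)^2}\,\bigl[c(1-y)-2(1-q)\bigr].$$

The bracket has derivative $c(2q-1)<0$. At $y=x$ we have $0.3054<q<0.3055$, so the bracket exceeds $1.414-1.390>0$. Hence $G$ is convex on $[0,x]$, and it suffices to check the endpoints:

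$$G(0)<1.55+\tfrac12(0.179)=1.6395,$$

$$G(x)<1.483175+0.2975(0.526)<1.6397 .$$

Both values are below $1.64$. ∎

### 4.3 Configuration with a Table

**Lemma 7.** *Let $\delta=0.218$ and $x=0.462$, and define $h$ by*

$$h(0)=0,\qquad h'(y)=\max\{3.086-4.33y,\ 1.617\}.$$

*Then $h$ is a profile, and $h(y)+F(y)\le1.5137$ on $[0,x]$.*

*Proof.* The slope is continuous, nonincreasing and greater than 1. It becomes constant at $y_1=1.469/4.33<x$. For $y\ge y_1$,

$$h(y)=1.617y+\kappa,\qquad \kappa=\frac{1.469^2}{8.66}\in(0.24918,\,0.24919).$$

In particular, $h(x)>0.9962>0.9959>H(x)$, so $h$ is a profile.

For $y\le y_1$, use (7) with $q=0.36$. This is permitted because $w>\delta$ and $\log(1/q)<1.474<s$. Here $h(y)=3.086y-2.165y^2$ and $w-\delta=0.282-y/2$, so

$$h(y)+s(w-\delta)=0.870252+0.32194y.$$

Since $\log(1/(1-q))<0.6439$,

$$h(y)+F(y)\le0.870252+0.32194y+0.218(1.474)+0.32195(1-y)<1.5136 .$$

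For $y\ge y_1$, direct completion gives

$$h(y)+F(y)\le1.617(0.782)+\kappa<1.5137 .$$

This covers the whole interval. ∎

## 5 Results

We now apply Proposition 5 in each model. The algorithms return an optimal tour with probability at least $2/3$ on every instance.

### 5.1 Time Complexity in Polynomial Space

**Theorem 1.** *The step-dependent TSP has a quantum algorithm with time $O^*(1.766^n)$, polynomial space and no QRAM. It also has a randomized classical algorithm with time $O^*(3.117^n)$ and polynomial space.*

*Proof.* Call $\tau$ *attainable* if every $\mathrm{Sol}(J,U)$ can be computed in time $2^{\tau|U|/2+o(n)}$ in the polynomial-space model. Quantum divide and conquer shows that $2$ is attainable (Appendix B).

Suppose $\tau$ is attainable. Apply Proposition 5 with the configuration of Lemma 6 and $\xi=0.405\tau$. It follows that

$$\max\{1.64,\ 0.9739+0.405\tau\}$$

is attainable. Six applications, rounding upward, give

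$$2\to1.784\to1.697\to1.662\to1.648\to1.642\to1.64 .$$

The number of applications is constant, so the space remains polynomial. Including the portal choices (2), the total time is

$$2^{0.8201n+o(n)}=O(1.766^n).$$

For the classical algorithm, replace amplification by independent repetition, and tree search by depth-first search stopped at the same size bound. Every square root in Lemmas 3 and 4, Proposition 5 and Appendix B disappears. The probability and space arguments are unchanged. The total time is $2^{1.6401n+o(n)}=O(3.117^n)$. ∎

### 5.2 Time Complexity with Read-Only QRAM

**Theorem 2.** *The step-dependent TSP has a quantum algorithm with time $O^*(1.69^n)$, polynomial quantum workspace, and $O^*(1.69^n)$ classical bits in read-only QRAM.*

*Proof.* Fix the portals, and consider the resulting instance with $m$ labels and $N\le n$ cities. Take $\delta=0.218$ and $x=0.462$.

First tabulate $\mathrm{Sol}$ on all subinstances with at most $\delta m$ labels. Each entry follows from smaller entries by trying the at most $n^L=2^{o(n)}$ clusters for its last label. The table takes classical time and space $2^{H(\delta)N+o(n)}$, where $H(\delta)<0.7566$.

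Next consider a subinstance with $m'\le xm$ labels, and put $\delta'=\delta/x<1/2$. The table covers all of its subinstances with at most $\delta'm'$ labels. Apply Proposition 5 to it with both size parameters equal to $\delta'$, with $\xi=0$, and with the profile $h(y)=y/\delta'$. This is a profile because $h(\delta')=1>H(\delta')$. Direct completion bounds (8) by

$$\max\left\{H(\delta'),\ \frac{1-\delta'}{\delta'}\right\}=\frac{x-\delta}{\delta}.$$

Such a subinstance has at most $xN$ cities. It is therefore solved in time $2^{\xi N/2+o(n)}$ with

$$\xi=\frac{x(x-\delta)}{\delta}<0.5172 .$$

Finally, apply Proposition 5 to the full instance, using this solver and the profile of Lemma 7. Since

$$H(x)+\xi<0.9959+0.5172<1.5137,$$

the search takes time $2^{0.75685N+o(n)}$. This also bounds the construction of the table. Including (2), the total is

$$2^{0.75695n+o(n)}=O(1.69^n),$$

because $\log1.69>0.7570$. The portals are enumerated classically, so the table is never written in superposition. ∎

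Table 1 compares the resulting bounds.

| Model | Previous base | This work |
|---|---|---|
| Quantum, polynomial space, no QRAM | 2 [9] | **1.766** |
| Quantum, with QRAM | 1.70961, writable [7] | **1.69**, read-only |
| Classical, polynomial space | 4 [8] | **3.117** |

*Table 1: Bases of the worst-case running time for the TSP with arbitrary binary costs and time-step constraints.*

## 6 Discussion

### 6.1 Exact Search

The gain comes from using the solutions of subinstances to restrict the remaining search. Earlier divide-and-conquer and set-system algorithms examine families of subsets chosen independently of the costs. The set-system framework cannot achieve a classical time–space product with base below $3.1818$ [11]. Theorem 1 passes that value with polynomial space and answers the polynomial-space question of [11] with a randomized algorithm.

For step-independent costs, including node compatibility and road restrictions alone, the subexponential algorithm of [16] is faster than Theorem 2. The time improvement in Theorem 2 therefore concerns time-step constraints and general step-dependent costs. To our knowledge, the polynomial-space bounds of Theorem 1 are new even for the ordinary weighted TSP.

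The algorithms assume fault-tolerant computation. The chosen value of $L$ makes the polynomial factors extremely large, so the results do not imply an advantage on present hardware.

### 6.2 Relation to Cl-QAOA

Cl-QAOA commits to one geometric clustering. Algorithm 1 keeps polynomially many candidates for each block and amplifies the event that all optimal clusters are among them. This gives global optimality, at the price of exponential time.

Either quantum algorithm can also replace QAOA inside the pipeline of [1], since prescribed entry and exit cities are time-step constraints. Every local problem with at most $N_{\max}$ cities is then solved exactly within the corresponding bound for $N_{\max}$. The assembled tour still depends on the initial clustering and need not be globally optimal.

## 7 Conclusion and Future Work

We have shown that the constrained TSP of [1] can be solved exactly in quantum time $O^*(1.766^n)$ with polynomial space, and in time $O^*(1.69^n)$ with read-only QRAM. Both bounds follow from one method, which samples a partial optimum, learns cluster lists from its extensions, and completes the tour from those lists.

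Several questions remain. Smaller lists would reduce the degree of the space bound. Combining learned lists with the set systems of [7] might lower the base further. We do not know whether general time-step constraints admit a subexponential algorithm.

## Appendix A: Coherent Implementation

Let $\Lambda\ge n$ be the input length. The error of each search routine can be reduced to $2^{-\Lambda^2}$ by polynomially many repetitions, keeping the best verified output.

Since $\mathrm{Sol}$ has a unique answer, we can implement an oracle for it by running its solver, copying the answer and reversing the solver. On states with clean workspace, this differs from the exact oracle by $O(2^{-\Lambda^2/2})$ in norm. There are at most $2^{O(\Lambda)}$ calls. Replacing them one at a time by exact calls changes the final state by $2^{-\Omega(\Lambda^2)}$.

All success probabilities being amplified are at least $2^{-O(n)}$, so these errors are negligible. Uniform random choices can be approximated to the same accuracy with polynomially many random bits. Halving the stated probability bounds absorbs both effects. Rounding real-valued search budgets upward costs only constant factors.

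Each search routine consists of polynomially many unitary runs followed by measurements. To call it coherently, give each run separate registers and defer the measurements. Within a run, calls to a subroutine and its inverse reuse the same registers. Each nesting level thus multiplies the space by at most a polynomial. Apart from the base solver below, both theorems use a constant number of levels.

## Appendix B: The Base Solver

We recall the quantum version of the Gurevich–Shelah recursion [8, 9]. Divide the labels into two nearly equal parts. Use quantum minimum finding over the support of the first part, and solve the two resulting subinstances recursively. A single label requires one evaluation of $f_b$.

At depth $j$, a subinstance has at most $N/2^j+L$ cities, and hence at most $2^{N/2^j+L}$ candidate supports. There are $O(\log n)$ levels. The product of the square roots of these counts is at most $2^{N+O(L\log n)}$.

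Reducing the error to $2^{-n^2}$ at each level contributes a total factor $n^{O(\log n)}$. The time is therefore $2^{N+o(n)}$. Calls to the next level are uncomputed and share one workspace, so space adds across levels and remains polynomial. Classical enumeration in the same recursion takes time $2^{2N+o(n)}$.
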